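\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Mbar}{\overline{M}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Curve counts on abelian threefolds]{Asymptotic enumerativity of curve counts\\ on abelian threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a general abelian threefold with a curve class of type $(d_1,d_2,d_3)$.
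For every $g\geq 4$ we determine the asymptotic number of isolated genus $g$ curves in this class, up to translation, as $d_1d_2d_3\to\infty$.
Almost all of them are nonsingular and infinitesimally rigid. Their number is asymptotic to the value of the Gromov-Witten invariant predicted by Bryan, Oberdieck, Pandharipande and Yin.

Oberdieck asked whether curves in primitive classes are always isolated and nonsingular. Both properties can fail.
We prove that in each genus the exceptions, taken over all types at once, have their moduli in a single proper Zariski closed subset of $M_g$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
\subsection{Overview}
Let $A$ be a complex abelian threefold. A class $\beta\in H_2(A,\BZ)$ is an alternating form on $H^1(A,\BZ)$.
The pair $(A,\beta)$ has \emph{type}
\[ \delta=(d_1,d_2,d_3),\qquad d_i>0,\quad d_1\,|\,d_2\,|\,d_3, \]
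if this form is a polarization with elementary divisors $d_i$. We set $D=d_1d_2d_3$.
The pairs of type $\delta$ have an irreducible moduli space of dimension $6$.
A statement holds for \emph{general} $(A,\beta)$ if it holds outside a proper Zariski closed subset, which may depend on $\delta$ and on the genus under consideration.

The reduced Gromov-Witten invariant $\mathsf N_{g,\delta}$ of \cite{BOPY} is a virtual count of genus $g$ curves of class $\beta$ modulo translation.
From the theory of $\text{K3}\times\p^1$, Oberdieck \cite[Theorem 5]{O} obtained
\begin{equation}\label{theta}
\sum_{g\geq2}\sum_{d\geq0}\mathsf N_{g,(1,1,d)}u^{2g-2}q^d
=\Big(2\sin\frac u2\Big)^2\prod_{m\geq1}\frac{(1-e^{iu}q^m)^2(1-e^{-iu}q^m)^2}{(1-q^m)^4}.
\end{equation}
For arbitrary $\delta$, the multiple cover formula conjectured in \cite[Section 7.6]{BOPY} predicts that $\mathsf N_{g,\delta}$ equals
\begin{equation}\label{mcf}
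\mathsf M_{g,\delta}=\sum_k \mathsf n(\delta,k)\,k^{2g-3}\,\mathsf N_{g,(1,1,D/k^2)} .
\end{equation}
The sum is over the divisors $k$ of $d_1d_2$ with $k^2|D$, and $\mathsf n(\delta,k)$ is the sum of the squares of the divisors of
\[ \gcd\Big(k,\,d_1,\,d_2,\,d_3,\,\frac{d_1d_2}k,\,\frac{d_1d_3}k,\,\frac{d_2d_3}k,\,\frac D{k^2}\Big). \]

Do these numbers count actual curves? The question is raised in \cite[Section 0.5]{O} for the types $(1,d,d')$.
There Oberdieck asks whether the curves of a given genus on a generic $A$ are finite in number up to translation, and whether they are nonsingular.
This is the analogue for abelian threefolds, in all genera, of the Clemens conjecture.
We show that the answer is negative as stated, but positive asymptotically, for every genus $g\geq4$ and for all types.

\subsection{Rigid curves}
Curves in $A$ are integral, their genus is the geometric genus, and they are counted up to translation.
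Let $M_g(A,\beta)$ be the space of maps of class $\beta$ from nonsingular genus $g$ curves.
A curve is \emph{isolated} if its normalization is an isolated point of $M_g(A,\beta)/A$.
It is \emph{regular} if it is nonsingular and its normal bundle has only the three sections given by translation.
Regular curves are isolated.

\begin{prop}\label{examples}
Let $d$ be even, and let $(A,\beta)$ be general of type $(1,d,d')$. The class $\beta$ contains infinitely many curves of genus $5$, and an isolated singular curve of genus $4$.
\end{prop}

The curves on general abelian threefolds sweep out countably many subvarieties of $M_g$, and these are dense \cite{CP}.
By our first result, the moving curves and the singular curves are not even Zariski dense.

\begin{thm}\label{rigid}
For every $g\geq4$ there is a dense Zariski open set $M_g^\circ\subset M_g$ with the following property.
For every type $\delta$ and general $(A,\beta)$ of type $\delta$, each map $f:C\to A$ of class $\beta$ with $[C]\in M_g^\circ$ is an isomorphism onto a regular curve.
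\end{thm}

\subsection{The number of curves}
Let $\mathsf R_{g,\delta}\leq \mathsf I_{g,\delta}$ be the numbers of regular and of isolated genus $g$ curves of class $\beta$ for general $(A,\beta)$ of type $\delta$.
Let $B_{2k}$ be the Bernoulli numbers, let $\sigma_r(n)=\sum_{a|n}a^r$, and set
\[ c_g=\frac{8(g-2)}{(2g-2)!\,|B_{2g-4}|}. \]
Our main result is the following.

\begin{thm}\label{count}
Fix $g\geq4$. As $D\to\infty$ through arbitrary types $\delta$,
\[ \mathsf R_{g,\delta}\ \sim\ \mathsf I_{g,\delta}\ \sim\ \mathsf M_{g,\delta}\ \sim\
c_g\sum_k \mathsf n(\delta,k)\,k^{2g-3}\,\sigma_{2g-5}(D/k^2). \]
The proportion of isolated curves with moduli in any given proper Zariski closed subset of $M_g$ tends to $0$.
\end{thm}

In particular, every class with $D$ sufficiently large contains regular curves of genus $g$ when $A$ is general.
No condition on the divisibility of $\beta$ is imposed.
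The multiple cover terms of \eqref{mcf} are visible in the count of embedded curves.
For example, as $p\to\infty$ through primes,
\[ \mathsf R_{4,(1,1,p^3)}\sim\tfrac23\,p^9,\qquad \mathsf R_{4,(p,p,p)}\sim\tfrac23\,p^{10}. \]

The curves are counted without virtual classes. The sum over $k$ arises as a Siegel mass, and the constant $c_g$ arises from the Hodge integral $\int_{\Mbar_g}\lambda_g\lambda_{g-1}\lambda_{g-2}$.
Thus Theorem~\ref{count} confirms \eqref{theta} and \eqref{mcf} to leading order by a count of actual curves.

Two limitations should be noted. We obtain no error term. We also neither use nor prove the equality $\mathsf N_{g,\delta}=\mathsf M_{g,\delta}$, so outside the types $(1,1,d)$ the comparison is with the predicted value of the invariant.

\subsection{Earlier work}
In genus $3$ the count reduces to a problem on lattices, see \cite{Deb,BOPY}.
In higher genus, Colombo and Pirola \cite{CP} proved the density of curves whose Jacobian contains an abelian threefold.
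Tayou and Tholozan \cite{TT} proved that Hodge loci equidistribute on relatively compact sets, and our lower bound follows their pull-push method.
The count in Theorem~\ref{count} also needs an upper bound, which we obtain from B\'ezout's theorem and the subvariety residual to the Jacobian locus in a complete intersection.

The passage from an Ax-Schanuel theorem to a uniform closed exceptional set follows ideas of Baldi, Klingler, Ullmo and Urbanik \cite{BKU,BU}.
To apply it to singular curves we express a double point by an algebraic condition which does not involve the lattice.
Local densities of alternating forms were computed in a different form by Hironaka and Sato \cite{HS}. Our recursion for them is modelled on that of Katsurada \cite{Kat} for quadratic forms.
The genus $5$ family of Proposition~\ref{examples} comes from a classical Prym map \cite{BCV,NR}. The singular curves are analogous to those found on abelian surfaces in \cite{KL}.

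\subsection{Plan of the paper}
Section~\ref{S:notation} fixes notation and proves Proposition~\ref{examples}.
Theorem~\ref{rigid} is proven in Section~\ref{S:rigid}.
In Section~\ref{S:mass} we evaluate the mass and compare it with \eqref{mcf}.
In Section~\ref{S:count} we count intersection points with the Jacobian locus and deduce Theorem~\ref{count}.

\section{Maps and Hodge structures}\label{S:notation}
\subsection{Notation}
Let $\Lambda=H^1(A,\BZ)$, equipped with the form $\beta$.
By the universal property of the Jacobian, maps $f:C\to A$ of class $\beta$ modulo translation correspond to isometric morphisms of Hodge structures
\[ f^*:\Lambda\to H^1(C,\BZ). \]
We call $f$ \emph{primitive} if $f^*\Lambda$ is a primitive sublattice.
An \emph{overlattice} of $\Lambda$ is a lattice $\Lambda\subset\Lambda'\subset\Lambda_\BQ$ on which $\beta$ is integral.
There are finitely many, and each defines an isogeny $A'\to A$.
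Every $f$ comes from a primitive map to $A'$ for a unique overlattice, the saturation of $f^*\Lambda$.

Let $K$ be the canonical bundle of $C$. A \emph{splitting} of $C$ is a decomposition
\[ H^0(K)=U\oplus U',\qquad \dim U=3. \]
A map $f$ determines a splitting: $U=f^*H^0(\Omega_A)$, and $U'$ is the annihilator of $f^*H^1(\CO_A)$. Consider the condition
\begin{enumerate}
\item[(R)] the product $U\otimes H^0(K)\to H^0(K^2)$ is surjective.
\end{enumerate}
By counting dimensions, (R) is equivalent to
\begin{equation}\label{iso}
\Sym^2U\oplus(U\otimes U')\xrightarrow{\ \sim\ }H^0(K^2).
\end{equation}
If (R) holds then $U$ has no base points, so $f$ is an immersion. The map $H^1(T_C)\to H^1(f^*T_A)$ is dual to the product in (R), so it is injective.
Hence the normal bundle of $f$ has $h^0=3$, and $f$ is isolated modulo translation.

We will use the following consequence of generic smoothness.
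Suppose given a constructible family of maps of class $\beta$, possibly with marked points, over the moduli space of pairs of type $\delta$.
If $A$ is general, every member over $A$ extends, within the family, over an analytic neighborhood of the period of $A$ in the Siegel space $\BH_3$.
We say that it \emph{spreads out}.

\subsection{Proof of Proposition \ref{examples}}
For a ramified double cover $C\to C_0$ let $A_0=J(C)/J(C_0)$.
Then $\Lambda_0=H^1(A_0,\BZ)$ is the anti-invariant lattice in $H^1(C,\BZ)$.
If $M$ is the square root of the branch divisor defining the cover, the codifferential of the Prym map is the product
\begin{equation}\label{prym}
\Sym^2H^0(K_{C_0}\otimes M)\to H^0(K_{C_0}^2\otimes M^2).
\end{equation}
A lattice of type $(1,2,2)$ has a sublattice of type $(1,d,d')$ whenever $d$ is even.
So a map of type $(1,2,2)$ gives one of type $(1,d,d')$ by composition with an isogeny.

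Let $C_0$ have genus $2$, with four branch points. Then $C$ has genus $5$, $\Lambda_0$ has type $(1,2,2)$, and there are $7$ moduli.
For $M\neq K_{C_0}$ the image of $C_0$ under $|K_{C_0}\otimes M|$ is not a conic, so \eqref{prym} is injective.
The Prym map is therefore dominant with fibers of positive dimension.
The image of $C$ in a threefold isogenous to $A_0$ has genus at least $3$. Hence $C$ maps birationally unless it is an \'etale double cover of a genus $3$ curve.
Such curves have only $6$ moduli and can be discarded. This proves the first claim.

Now let $C_0$ be elliptic, with six branch points. Then $C$ has genus $4$ and $\Lambda_0$ has type $(1,1,2)$.
Since $\deg M=3$, the map \eqref{prym} is an isomorphism, so the Prym map is dominant.
The target of \eqref{prym} is the invariant part of $H^0(K^2)$, and $U\cdot U'$ is the anti-invariant part. Thus (R) holds.

Take ramification points $p_1,p_2,p_3$. Let $\gamma_{12},\gamma_{23}$ be the loops over simple arcs which join their images and meet only at an endpoint.
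These loops are anti-invariant and have intersection number $\pm1$, so their duals span a unimodular plane in $\Lambda_0$.
The classes in $\Lambda_0$ with even integral over $\gamma_{12}$ therefore form a lattice $\Lambda$ of type $(1,2,2)$.
The integral from $p_1$ to $p_2$ of an anti-invariant harmonic form is half of its integral over $\gamma_{12}$.
Hence $p_1$ and $p_2$ have the same image in the threefold defined by $\Lambda$, and in its quotients.
These maps are birational onto their images by the Riemann-Hurwitz formula, and they are isolated by (R). \qed

\section{Rigidity and smoothness}\label{S:rigid}
\subsection{Overview}
We define a dense set of splittings for which $f$ must be an embedding. We then confine the maps with other splittings to a closed subset of $M_g$.
Throughout this section $C$ is non-hyperelliptic of genus $g\geq4$.

\subsection{Good splittings}
A splitting is \emph{good} if it satisfies (R) and
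\begin{enumerate}
\item[(E)] for all $x\neq y$ in $C$ and all $\eta\in H^0(K(x+y))\setminus H^0(K)$, the product
\[ U\otimes(U'\oplus\BC\eta)\to H^0(K^2(x+y)) \]
is injective.
\end{enumerate}
Both conditions are constructible.

\begin{lemma}\label{embed}
Let $(A,\beta)$ be general. A map $f:C\to A$ of class $\beta$ with good splitting is an isomorphism onto a regular curve.
\end{lemma}
\begin{proof}
By (R) we only need to show that $f$ is injective. Suppose $f(x)=f(y)$ with $x\neq y$.
The data $(C,f,x,y)$ spread out over an open set $S\subset\BH_3$.
The Kodaira-Spencer map
\[ T_AS\to H^1(T_C(-x-y)) \]
is injective, because the variation of $H^1(C)$ determines that of $H^1(A)$.

Over $S$ we have a morphism of variations of mixed Hodge structure
\[ f^*:H^1(A)=H^1(A,\{f(x)\})\to H^1(C,\{x,y\}). \]
The graded pieces of the Hodge filtration on the target are $H^0(K)$ and $H^1(\CO(-x-y))$.
Let $Q$ be the image of $H^1(\CO_A)$ in the latter.
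Since $f^*$ is flat, every Kodaira-Spencer class $\xi$ satisfies $\xi\cdot U\subset Q$.

The space $Q$ maps isomorphically to $f^*H^1(\CO_A)\subset H^1(\CO_C)$.
Its annihilator in $H^0(K(x+y))$ thus has dimension $g-2$ and meets $H^0(K)$ in $U'$. It is therefore of the form $U'\oplus\BC\eta$ with $\eta$ not holomorphic.
So $\xi$ annihilates $U\cdot(U'\oplus\BC\eta)$.
By (E) this subspace has dimension $3g-6$, while $h^0(K^2(x+y))=3g-1$. Hence $\dim S\leq5$, a contradiction.
\end{proof}

\begin{lemma}\label{generic}
A general splitting of $C$ is good.
\end{lemma}
\begin{proof}
\noindent\textbf{Step 1.} Condition (R) is classical, and we recall the argument.
Let $E$ be a sum of $g-2$ general points. Then $|K-E|$ is a base point free pencil.
By the base point free pencil trick, the product $H^0(K-E)\otimes H^0(K)\to H^0(K^2(-E))$ has kernel $H^0(\CO(E))=\BC$. It is onto since the target has dimension $2g-1$.
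The restriction $H^0(K)\to K|_E$ is also onto.
So (R) holds for the span of $H^0(K-E)$ and a form with no zero on $E$.

Fix a general $U$. It satisfies (R) and maps $C$ birationally onto a nodal plane curve.
The complements $U'$ form an affine space over $\Hom(H^0(K)/U,U)$.

\vspace{4pt}\noindent\textbf{Step 2.} By \eqref{iso}, a failure of (E) is a relation
\begin{equation}\label{fail}
\omega\eta\in U\cdot U',\qquad 0\neq\omega\in U,
\end{equation}
where necessarily $\omega(x)=\omega(y)=0$. The triples $(x,y,[\omega])$ with $\omega(x)=\omega(y)=0$ form a variety $T$ of dimension $2$. Indeed, $[\omega]$ is determined by $x,y$ unless they lie over a node.

Fix a point of $T$, and set $\overline U=U/\BC\omega$ and $\overline H=H^0(K)/\BC\omega$. By \eqref{iso},
\[ H^0(K^2)/\omega H^0(K)\ \cong\ \overline U\cdot\overline H\ \subset\ \Sym^2\overline H. \]
The class $\theta$ of $\omega\eta$ in this space is nonzero and, up to scalar, independent of $\eta$.
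A complement $U'$ gives a decomposition $\overline U\cdot\overline H=\Sym^2\overline U\oplus(\overline U\otimes U')$.
If \eqref{fail} holds for some $\eta$, the first component of $\theta$ vanishes.

This component is an affine function of $U'$. Let $\rho\in\{0,1,2\}$ be the rank of the image $\theta_0$ of $\theta$ in $\overline U\otimes(H^0(K)/U)$.
Up to sign, the linear part of the function sends $s\in\Hom(H^0(K)/U,U)$ to the image of $(1\otimes s)\theta_0$ in $\Sym^2\overline U$.
It has rank $3$ if $\rho=2$, and rank $2$ if $\rho=1$. If $\rho=0$, the function is the nonzero constant $\theta$.

Thus a point of $T$ excludes a set of complements of codimension at least $3$ if $\rho=2$, of codimension at least $2$ if $\rho=1$, and none if $\rho=0$.
It suffices to show that the points with $\rho=1$ which exclude some complement form a set of dimension at most $1$.

\vspace{4pt}\noindent\textbf{Step 3.} At such a point $\theta$ is a product. After adding a holomorphic form to $\eta$ we have
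\[ \omega\eta=\omega_2\,\omega_3,\qquad \omega_2\in U\setminus\BC\omega,\quad \omega_3\in H^0(K). \]
Let $B$ be the base divisor of the pencil spanned by $\omega,\omega_2$.
It is a fiber of $C\to\p^2$, so $\deg B\leq2$, and only finitely many $B$ have degree $2$.
The function $\eta/\omega_2=\omega_3/\omega$ is nonconstant, with polar divisor at most $B+x+y$. Hence $h^0(B+x+y)\geq2$.

For each $B$ of degree $2$ this confines $(x,y)$ to a proper closed subset of $C^2$, since $h^0(B)=1$ and $g\geq4$.
Otherwise $\deg B=1$, and $B+x+y$ belongs to one of the finitely many pencils of degree $3$ on $C$.
In both cases $(x,y)$ moves in dimension at most $1$. The same then holds for $(x,y,[\omega])$.
\end{proof}

\subsection{Proof of Theorem \ref{rigid}}
Let $M$ be the moduli space of non-hyperelliptic genus $g$ curves with symplectic level $3$ structure, and let $\mathbf G=\Sp_{2g}(\BC)$.
The symplectic isomorphisms $e:\BC^{2g}\to H^1_{\mathrm{dR}}(C)$ form an algebraic principal $\mathbf G$-bundle $P\to M$.
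The Gauss-Manin connection foliates $P$, and its monodromy is Zariski dense in $\mathbf G$.
The Ax-Schanuel theorem \cite[Theorem A]{BCFN} then gives the following.

\begin{quote}
Let $V\subset P$ be an irreducible subvariety, and let $\mathcal V$ be an irreducible analytic subset of the intersection of $V$ with a leaf.
If $\dim V<\dim\mathcal V+\dim\mathbf G$, the image of $\mathcal V$ lies in an irreducible subvariety of $M$ whose monodromy is not Zariski dense in $\mathbf G$.
\end{quote}

Fix an orthogonal decomposition $\BC^{2g}=W\oplus W'$ with $\dim W=6$.
Let $\Sigma\subset P$ be the locus where $H^0(K)$ is the sum of its intersections with $e(W)$ and $e(W')$.
This condition places $e^{-1}H^0(K)$ in a product of two Lagrangian Grassmannians, which has codimension $3g-9$.
Hence $\Sigma$ is irreducible of dimension $\dim\mathbf G+6$.
Every point of $\Sigma$ defines a splitting, and every splitting arises in this way.
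Let $\Sigma'\subset\Sigma$ be the closure of the locus where the splitting is not good. By Lemma~\ref{generic},
\[ \dim\Sigma'\leq\dim\mathbf G+5. \]
Let $\Sigma''$ be the set of $e\in\Sigma'$ at which the leaf through $e$ meets $\Sigma'$ in dimension at least $6$.

\vspace{4pt}\noindent\textbf{Step 1.} \emph{The set $\Sigma''$ is Zariski closed.}
Choose \'etale coordinates $t$ on an open set of $M$. The horizontal lifts of the coordinate vector fields are algebraic.
So the Taylor expansions of the equations of $\Sigma'$ along the leaf through $e$ have coefficients regular in $e$.
Let $I_e\subset\BC[[t]]$ be the ideal they generate.
Its dimension is at most $5$ if and only if there are linear forms $\ell_1,\dots,\ell_5$ and an integer $r$ such that
$I_e+(\ell_1,\dots,\ell_5)+(t)^{r+1}$ has colength at most $r$.
For fixed $\ell_i$ and $r$ this is a Zariski open condition on $e$.

\vspace{4pt}\noindent\textbf{Step 2.} \emph{The image of $\Sigma''$ in $M$ is not Zariski dense.}
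Otherwise it contains an open set, and hence a curve with Mumford-Tate group $\mathrm{GSp}_{2g}$.
By Ax-Schanuel this curve lies on an irreducible subvariety $Y$ of positive dimension whose monodromy is not dense.
The generic Mumford-Tate group on $Y$ is $\mathrm{GSp}_{2g}$, so the connected algebraic monodromy group is normal in $\mathbf G$ by \cite[Theorem 1]{And}.
It is therefore trivial. Then the period map is constant on $Y$, which contradicts the Torelli theorem.

\vspace{4pt}\noindent\textbf{Step 3.} Let $M_g^\circ$ be the set of curves which have no nontrivial automorphisms and lie outside the closure of the image of $\Sigma''$.
It does not depend on $\delta$.
Let $A$ be general, and let $f:C\to A$ be a map of class $\beta$ whose splitting is not good.
It spreads out to a family of such maps over an open set $S\subset\BH_3$.
Choose $e$ with $e(W)=f^*H^1(A,\BC)$.
Parallel transport of $e$ maps $S$ holomorphically to the intersection of $\Sigma'$ with a leaf.
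This map is injective, since $W\cap e^{-1}H^0(K)$ is the period of $A$.
Hence $e\in\Sigma''$ and $[C]\notin M_g^\circ$. Lemma~\ref{embed} completes the proof. \qed

\section{The mass formula}\label{S:mass}
\subsection{Overview}
Let $(L,\psi)$ be the unimodular symplectic lattice of rank $2g$, and let $(\Lambda,\beta)$ have type $\delta$.
The isometric embeddings $\varphi:\Lambda\to L$ form finitely many $\Sp(L)$-orbits.
The stabilizer $\Gamma_\varphi$ is a lattice in $\Sp(\varphi(\Lambda)^\perp_\BR)\cong\Sp_{2g-6}(\BR)$. Define the mass
\[ \mu(\delta)=\sum_{\varphi \bmod \Sp(L)}\frac{\vol(\Gamma_\varphi\backslash\Sp_{2g-6}(\BR))}{\vol(\Sp_{2g-6}(\BZ)\backslash\Sp_{2g-6}(\BR))}, \]
and let $m(\delta)$ be the same sum over primitive embeddings. Writing $\delta'$ for the type of an overlattice $\Lambda'$, we have
\begin{equation}\label{sat}
\mu(\delta)=\sum_{\Lambda'}m(\delta').
\end{equation}
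We will prove the following evaluation.

\begin{prop}\label{mass}
For $g\geq4$, $\displaystyle\ \mu(\delta)=\sum_k\mathsf n(\delta,k)\,k^{2g-3}\sigma_{2g-5}(D/k^2)$.
\end{prop}

\subsection{Local densities}
For an alternating form $\beta$ on $\BZ_p^r$ let
\[ \alpha_p(\beta,g)=\lim_{n\to\infty}p^{n\binom r2}\vol\big\{\varphi\in\Hom(\BZ_p^r,L_p)\ \big|\ \varphi^*\psi\equiv\beta\bmod p^n\big\}, \]
where $\Hom(\BZ_p^r,L_p)$ has volume $1$. Siegel's formula takes the form
\begin{equation}\label{siegel}
\mu(\delta)=D^{2g-5}\prod_{p|D}\frac{\alpha_p(\delta,g)}{\alpha_p((1,1,1),g)}.
\end{equation}

We recall the reason. By Witt's theorem, the variety $Y_\beta$ of isometric embeddings is $\Sp_{2g}/\Sp_{2g-6}$ over every field of characteristic $0$.
Both groups satisfy strong approximation.
So an orbit in $Y_\beta(\BZ)$ is the same as a choice of $\Sp(L_p)$-orbit in $Y_\beta(\BZ_p)$ for every $p$.
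The covolume of $\Gamma_\varphi$ is a constant times $\prod_p\vol(\Gamma_{\varphi,p})^{-1}$, where $\Gamma_{\varphi,p}$ is the local stabilizer.

The density $\alpha_p$ is the volume of $Y_\beta(\BZ_p)$ for the fiber measure of $\varphi\mapsto\varphi^*\psi$.
Composition with $h\in\mathrm{GL}_6(\BQ)$ multiplies this measure by $|\det h|_p^{2g-5}$, and multiplies the Pfaffian of $\beta$ by $\det h$.
Hence the local orbit of $\varphi$ has volume $|D|_p^{2g-5}/\vol(\Gamma_{\varphi,p})$, up to a constant independent of $\beta$.
This gives \eqref{siegel} up to a constant, which is fixed by $\mu(1,1,1)=1$.

Let $x=p^{5-2g}$, and let $F_{a,b,c}$ be the factor at $p$ in \eqref{siegel} for the type $(p^a,p^b,p^c)$. It is symmetric in the indices.
Suppose $\beta$ has corank $2t$ modulo $p$. Counting isometric injections over $\mathbb F_p$ and applying Hensel's lemma, we find that the primitive embeddings have density $\prod_{j=0}^{t+2}(1-p^{2j-2g})$.
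Sorting embeddings by their saturation gives
\begin{equation}\label{poly}
F_{a,b,c}(x)=\sum_{\Lambda_p'\supset\Lambda_p}x^{\operatorname{length}(\Lambda'_p/\Lambda_p)}\prod_{i=1}^{t(\Lambda_p')}(1-p^{2i-1}x).
\end{equation}
In particular $F_{a,b,c}$ is a polynomial in $x$ which does not depend on $g$.

\begin{lemma}\label{recursion}
If $c\geq\max(a,b,1)$, then
\[ F_{a,b,c}(x)=xF_{a,b,c-1}(x)+F_{0,a,b}(p^2x). \]
\end{lemma}
\begin{proof}
We may assume $g$ is large. Write $\Lambda_p=\Lambda_1\perp\langle e,f\rangle$, with $\Lambda_1$ of type $(p^a,p^b)$ and $\beta(e,f)=p^c$.
The embeddings with $\varphi(f)\in pL_p$ are those which extend to $f/p$. They contribute $xF_{a,b,c-1}(x)$.

The vector $f_0=\varphi(f)$ is primitive with probability $1-p^{-2g}$. In this case write $L_p=\langle e_0,f_0\rangle\perp L'$ with $\psi(e_0,f_0)=1$.
The equations involving $f$ say that
\[ \varphi(e)=p^ce_0+w+sf_0,\qquad\varphi(z)=\varphi'(z)+\ell(z)f_0\quad(z\in\Lambda_1), \]
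with $w\in L'$, $s\in\BZ_p$, $\varphi':\Lambda_1\to L'$ and $\ell\in\Lambda_1^\vee$.
The remaining equations say that $\varphi'$ is isometric and that
\[ p^c\ell+\psi(w,\varphi'(\,\cdot\,))=0\quad\text{in }\Lambda_1^\vee. \]
For fixed $\varphi'$, the density of this linear system is the index of the image of the left side.
The image of the second term already contains $p^c\Lambda_1^\vee$. So the term $p^c\ell$ may be dropped.
What remains is the density $\alpha'=\alpha_p(\Lambda_1\perp0,g-1)$ of a form of rank $5$.

The solutions with $w\in pL'$ contribute $p^{4-(2g-2)}\alpha'$ to $\alpha'$. Those with $w$ primitive contribute
\[ (1-p^{2-2g})\,\alpha_p(\Lambda_1,g-2)=\alpha_p((1,p^a,p^b),g-1). \]
Hence $\alpha'=\alpha_p((1,p^a,p^b),g-1)/(1-p^{6-2g})$.
Dividing $(1-p^{-2g})\alpha'$ by $\alpha_p((1,1,1),g)=\prod_{j=0}^2(1-p^{2j-2g})$ gives $F_{0,a,b}(p^2x)$.
\end{proof}

\subsection{Proof of Proposition \ref{mass}}
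Let $v=a+b+c$. The factor at $p$ of the claimed formula is $x^{-v}\Phi_{a,b,c}(x)$, where
\[ \Phi_{a,b,c}(x)=\sum_{i,j}p^{2i+2j}\,(x^j+x^{j+1}+\dots+x^{v-j}), \]
summed over $0\leq i\leq\min(j,a,b,c,a+b-j,a+c-j,b+c-j,v-2j)$.
We must show $\Phi=F$. We claim that for $a\leq b\leq c+1$,
\begin{equation}\label{free}
(1-x)\,\Phi_{a,b,c}(x)=\sum_{0\leq i\leq\min(j,a,a+b-j)}p^{2i+2j}(x^j-x^{v+1-j}).
\end{equation}

Consider first the pairs in \eqref{free} with $i+2j\leq v$. They satisfy $3i\leq v\leq3c+2$ and $2(i+j)\leq v+a\leq2a+2c+1$.
Hence $i\leq c$ and $i+j\leq a+c$. These are exactly the pairs which occur in $\Phi$.

For the other pairs fix $n=i+j\leq a+b$. We have $v+1-n\geq b\geq\max(n/2,n-a)$, so they are given by all $j$ with $v+1-n\leq j\leq n$.
Their terms cancel under $j\mapsto v+1-j$. This proves \eqref{free}.

For $a\leq b\leq c$ and $c\geq1$ we apply \eqref{free} twice and obtain
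\[ \Phi_{a,b,c}(x)-x\Phi_{a,b,c-1}(x)=\sum_{i=0}^ap^{2i}\sum_{j=i}^{a+b-i}(p^2x)^j=\Phi_{0,a,b}(p^2x). \]
Since $\Phi_{0,0,0}=F_{0,0,0}=1$, Lemma~\ref{recursion} and induction on $v$ give $\Phi=F$. \qed

\subsection{Two estimates}
The term $k=1$ of Proposition~\ref{mass} shows $\mu(\delta)\geq D^{2g-5}$.

\begin{lemma}\label{estimates} Let $g\geq4$ and $D\to\infty$.
\begin{enumerate}
\item[(a)] For fixed $D_0$, the number of overlattices with Pfaffian at most $D_0$ is $o(\mu(\delta))$.
\item[(b)] $\mathsf M_{g,\delta}\sim c_g\,\mu(\delta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) At $x=1/p$ only unimodular overlattices contribute to \eqref{poly}.
By $F=\Phi$, the number of unimodular overlattices of $\Lambda$ is thus $\sum_k\mathsf n(\delta,k)k^3\sigma_1(D/k^2)$.
The gcd defining $\mathsf n(\delta,k)$ divides both $k$ and $D/k^2$, so $\mathsf n(\delta,k)\leq2D/k$. The sum is therefore $O(D^{2+\varepsilon})$.
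An overlattice with Pfaffian at most $D_0$ has index at most $D_0$ in a unimodular one. The claim follows from $\mu(\delta)\geq D^3$.

(b) The coefficient of $u^{2g-2}$ in \eqref{theta} is a quasi-modular form of weight $2g-4\geq4$ with constant term $2(-1)^g/(2g-2)!$.
Up to a cusp form and the derivative of a quasi-modular form, it is this constant times the Eisenstein series
\[ 1-\frac{4g-8}{B_{2g-4}}\sum_{d\geq1}\sigma_{2g-5}(d)q^d. \]
Hence $\mathsf N_{g,(1,1,d)}\sim c_g\sigma_{2g-5}(d)$ as $d\to\infty$.
It remains to see that the terms with $D/k^2$ bounded are negligible, both in \eqref{mcf} and in Proposition~\ref{mass}.
There are boundedly many such terms, and $\mathsf n(\delta,k)$ is bounded on them. Their sum is $O(D^{g-3/2})=o(D^{2g-5})$.
\end{proof}

\section{Intersections with the Jacobian locus}\label{S:count}
\subsection{Overview}
Primitive maps to $A$ correspond to intersection points of the Jacobian locus with a locally symmetric variety $Z(A)$ of complementary dimension.
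Equidistribution gives a lower bound for the number of intersection points of $Z(A)$ with any subvariety.
Applied to a residual subvariety, this lower bound gives the matching upper bound.

Let $G=\Sp(L_\BR)$, and let $\Gamma\subset\Sp(L)$ be the principal congruence subgroup of level $3$, of index $N$.
The quotient $\CA=\Gamma\backslash\BH_g$ is nonsingular of dimension $3g-3+\kappa$, where $\kappa=\dim\BH_{g-3}$. Define
\[ Z(A)=\Gamma\backslash\big\{(J,\varphi)\big\}, \]
where $J\in\BH_g$ is a Hodge structure on $L$ and $\varphi:\Lambda\to L$ is a primitive isometric morphism of Hodge structures.
It is a finite union of arithmetic quotients of $\BH_{g-3}$, and $Z(A)\to\CA$ is finite and unramified.
As $A$ varies, these varieties form an algebraic family.
The numbers of intersection points considered below are therefore constant for general $A$.
In Sections \ref{SS:lower} and \ref{SS:upper}, limits are taken as $D\to\infty$ through types with $m(\delta)\neq0$.

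\subsection{Chern forms}
Let $\lambda_i$ be the Chern forms of the Hodge bundle $\BE$.
The algebra of $G$-invariant forms on $\BH_g$ is generated by the $\lambda_i$, subject to $c(\BE)c(\BE^\vee)=1$, and it satisfies Poincar\'e duality.
By the proportionality theorem,
\[ \gamma_h:=\int_{\CA_h}\lambda_1\cdots\lambda_h=\prod_{i=1}^h\frac{|B_{2i}|}{4i} \]
on the moduli stack of principally polarized abelian varieties of dimension $h$. See \cite{vdG} for these facts. Set
\[ \tau=\lambda_g\lambda_{g-1}\lambda_{g-2},\qquad \varpi=\lambda_1\cdots\lambda_{g-3},\qquad \gamma=\gamma_{g-3}/\gamma_g. \]

An invariant form $\alpha$ of degree $2\kappa$ restricts on $\BH_{g-3}$ to $a(\alpha)\varpi$ for a constant $a(\alpha)$.
The relations imply $\tau\lambda_i=0$ for $i\geq g-2$. Hence $\tau\alpha=a(\alpha)\tau\varpi$, and
\begin{equation}\label{volumes}
\int_\CA\tau\alpha=a(\alpha)N\gamma_g,\qquad\int_{Z(A)}\alpha=a(\alpha)N\gamma_{g-3}\,m(\delta).
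\end{equation}
The second equation follows from the definition of $m(\delta)$.
Finally $2\tau=\lambda_{g-1}^3$, so \cite[Theorem 4]{FP} gives
\begin{equation}\label{constant}
\gamma\int_{\Mbar_g}\tau=\frac\gamma2\cdot\frac{|B_{2g}|}{2g}\,\frac{|B_{2g-2}|}{2g-2}\,\frac1{(2g-2)!}=c_g.
\end{equation}

\subsection{The lower bound}\label{SS:lower}
Let $V\subset\CA$ be a nonsingular locally closed subvariety of dimension $3g-3$.
Let $t(V,\delta)$ be the number of points at which $Z(A)\to\CA$ meets $V$ transversally, for general $A$.

\begin{prop}\label{lower}
$\displaystyle\ \liminf\frac{t(V,\delta)}{m(\delta)}\geq\gamma\int_V\tau$.
\end{prop}
\begin{proof}
Write $L=L_1\perp L_2$ with $L_1$ of rank $6$, and let $G_i=\Sp(L_{i,\BR})$.
Fix a Hodge structure on $L$ compatible with this decomposition, with stabilizer $K_G\subset G$.
Set $K_2=K_G\cap G_2$ and $X=\Gamma\backslash G$.

\vspace{4pt}\noindent\textbf{Step 1.} An isometry $\iota:\Lambda_\BR\to L_{1,\BR}$ induces a Hodge structure on $\Lambda$, and hence a threefold $A_\iota$.
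The set
\[ O_\iota=\{\Gamma h\in X\ |\ h\iota(\Lambda)\text{ is a primitive sublattice of }L\} \]
is a finite union of closed $G_2$-orbits, and $O_\iota/K_2=Z(A_\iota)$.
Let $\nu_\iota$ be the probability measure on $O_\iota$ induced by a Haar measure of $G_2$.

The isometries $\iota$ modulo $\Aut(\Lambda,\beta)$ form a homogeneous space of $G_1$ of finite volume. Let $\nu_\delta$ be the average of the $\nu_\iota$ over it.
This measure is invariant under $H=G_1\times G_2$ and is supported on finitely many closed $H$-orbits.
The orbit of $\Gamma h$ determines $\delta$, as the type of $L\cap hL_{1,\BR}$.

The group $H$ is semisimple without compact factors and has finite centralizer.
It is a maximal connected subgroup, since $\operatorname{Lie}G/\operatorname{Lie}H=L_{1,\BR}\otimes L_{2,\BR}$ is irreducible.
For such a subgroup, the invariant probability measures on any sequence of distinct closed orbits of finite volume converge weakly to the Haar probability measure $\nu$ on $X$.
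This is the theorem of Mozes and Shah \cite{MS} combined with the non-divergence theorem of Dani and Margulis, see also \cite{CU,EMV}.
Thus $\nu_\delta\to\nu$.

\vspace{4pt}\noindent\textbf{Step 2.} Consider the fibration $\pi:X/K_2\to\CA$, with compact fiber $K_G/K_2$.
The $G_2$-orbits foliate $X/K_2$, and $\pi^*\varpi$ is an invariant volume form on the leaves.
Orient the fibers of $\pi$. Let $\Omega$ be the form on $X/K_2$ induced by an invariant volume form on $G/G_2$, normalized by $\int\Omega\wedge\pi^*\varpi=1$.

The fiber integral $\pi_*\Omega$ is an invariant form of degree $6g-6$.
For every invariant $\alpha$ of degree $2\kappa$ we have $\int_\CA\pi_*\Omega\wedge\alpha=a(\alpha)$. By \eqref{volumes} and Poincar\'e duality,
\[ \pi_*\Omega=\frac\tau{N\gamma_g}. \]

The manifold $\pi^{-1}(V)$ has dimension complementary to the leaves. Let $\widetilde V$ be its open subset of transverse points.
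The restriction of $\Omega$ to $\pi^{-1}(V)$ vanishes outside $\widetilde V$.
It is positive on $\widetilde V$, because $V$ and the images of the leaves are complex.

\vspace{4pt}\noindent\textbf{Step 3.} In a flow box, a $G_2$-invariant measure is the product of the volume $\varpi$ on the leaves and a transverse measure.
In this way it induces a measure on $\widetilde V$, and weak convergence is preserved.
The measure induced by $\nu$ is $\Omega$.
By \eqref{volumes}, the measure induced by $\nu_\iota$ counts the transverse intersection points of $Z(A_\iota)$ with $V$, each with weight $1/(N\gamma_{g-3}m(\delta))$.
Almost every $A_\iota$ is general, and total mass is lower semicontinuous under weak limits. Hence
\[ \liminf\frac{t(V,\delta)}{N\gamma_{g-3}\,m(\delta)}\ \geq\ \int_{\widetilde V}\Omega\ =\ \frac1{N\gamma_g}\int_V\tau. \qedhere \]
\end{proof}

\subsection{The upper bound}\label{SS:upper}
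Let $\CA^*$ be the Satake compactification, and let $\lambda=\det\BE$ be its ample line bundle. We need two facts.
\begin{enumerate}
\item[(i)] The Chern classes of the canonical extension of $\BE$ to a nonsingular toroidal compactification are pulled back from $H^*(\CA^*,\BC)$ \cite{GP}.
\item[(ii)] Consider a polarized variation of Hodge structure with unipotent local monodromy on the complement of a normal crossing divisor in a nonsingular projective variety.
Polynomials in the Chern forms of its Hodge bundles are integrable, and they represent the corresponding classes of the canonical extensions \cite{CKS,Kol}.
\end{enumerate}
By (i) we may lift $\tau$ to a class $\widetilde\tau\in H^{6g-6}(\CA^*,\BC)$.
Let $V\subset\CA^*$ be an irreducible subvariety of dimension $3g-3+j$ which meets $\CA$.
Applying (ii) to a resolution of its strict transform gives
\begin{equation}\label{lift}
\int_{V\cap\CA}\tau\lambda_1^j=\big\langle\widetilde\tau\,c_1(\lambda)^j,[V]\big\rangle.
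\end{equation}

Let $V_0\subset\CA^*$ be the closure of the Jacobian locus.
Let $s(\delta)$ be the number of isolated points in the preimage of $V_0$ in $Z(A)$, for general $A$.

\begin{prop}\label{upper}
$\displaystyle\ \limsup\frac{s(\delta)}{m(\delta)}\leq\gamma\int_{V_0\cap\CA}\tau$.
\end{prop}
\begin{proof}
Choose $n$ such that $\lambda^n$ is very ample and $I_{V_0}\otimes\lambda^n$ is globally generated.
Let $V$ be the zero scheme of $\kappa$ very general sections of $I_{V_0}\otimes\lambda^n$.
By Bertini's theorem $V$ is generically reduced of pure dimension $3g-3$, and no component lies in the boundary.
Let $V_0,V_1,\dots,V_r$ be its components. Then $\sum_i[V_i]=n^\kappa c_1(\lambda)^\kappa\cap[\CA^*]$, so \eqref{lift} gives
\begin{equation}\label{link}
\sum_{i=0}^r\int_{V_i\cap\CA}\tau=n^\kappa\int_\CA\tau\lambda_1^\kappa.
\end{equation}

For a fixed $A$ and general sections, the preimage of $V\setminus V_0$ in $Z(A)$ is finite.
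This condition is constructible in $A$ and the sections, and there are countably many types.
So for our very general sections it holds for every $\delta$ and general $A$.
The points counted by $s(\delta)$ are then isolated in the preimage of $V$.

Let $V_i^\circ$ be the nonsingular locus of $V_i\cap\CA$ with the other components removed.
On a projective variety of dimension $\kappa$, the number of isolated common zeros of $\kappa$ sections of a globally generated line bundle is at most its degree.
We apply this to a compactification of $Z(A)$ and use (ii), \eqref{volumes} and \eqref{link}:
\[ s(\delta)+\sum_{i=1}^rt(V_i^\circ,\delta)\ \leq\ n^\kappa\int_{Z(A)}\lambda_1^\kappa\ =\ m(\delta)\,\gamma\sum_{i=0}^r\int_{V_i\cap\CA}\tau. \]
Divide by $m(\delta)$ and apply Proposition~\ref{lower} to $V_1^\circ,\dots,V_r^\circ$.
\end{proof}

\subsection{Proof of Theorem \ref{count}}
Let $M'\subset M_g^\circ$ be any dense Zariski open set. For general $A$ of type $\delta$ consider two counts of primitive maps modulo translation:
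\begin{itemize}
\item $\mathsf r(\delta)$ is the number of those with domain in $M'$,
\item $\mathsf i(\delta)$ is the number of isolated ones, each weighted by $1/|\Aut(C,f^*)|$.
\end{itemize}
By Theorem~\ref{rigid} we have $\mathsf r(\delta)\leq\mathsf i(\delta)$. Both vanish if $m(\delta)=0$.

A pair $(C,f^*)$ has $N/|\Aut(C,f^*)|$ level $3$ structures up to isomorphism.
The Jacobian locus is open in $V_0$. By the Torelli theorem its points are the orbits of $-1$ on the moduli space of curves with level structure.
Over $M'$ these orbits have two elements. Let $V'$ be the nonsingular part of the locus of Jacobians of curves in $M'$. We obtain
\[ \frac2N\,t(V',\delta)\leq\mathsf r(\delta)\leq\mathsf i(\delta)\leq\frac2N\,s(\delta),\qquad\int_{V_0\cap\CA}\tau=\frac N2\int_{\Mbar_g}\tau. \]
Propositions \ref{lower} and \ref{upper} and equation \eqref{constant} now give
\begin{equation}\label{primitive}
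\mathsf r(\delta)\sim\mathsf i(\delta)\sim c_g\,m(\delta)
\end{equation}
as $D\to\infty$ through types with $m(\delta)\neq0$.

To count all maps we sum over the overlattices $\Lambda'$ of $\Lambda$. If $A$ is general, so are the finitely many threefolds $A'$.
The overlattices of bounded Pfaffian have finitely many types, so by Lemma~\ref{estimates}(a) they contribute $o(\mu(\delta))$ to each sum.
We apply \eqref{primitive} to the others and use \eqref{sat}:
\[ \sum_{\Lambda'}\mathsf r(\delta')\ \sim\ \sum_{\Lambda'}\mathsf i(\delta')\ \sim\ c_g\,\mu(\delta). \]

By Theorem~\ref{rigid}, the first sum is the number of regular curves with moduli in $M'$.
Every other isolated curve contributes at least $1/(84(g-1))$ to the difference of the two sums, so there are only $o(\mu(\delta))$ of them.
Hence
\[ \mathsf R_{g,\delta}\sim\mathsf I_{g,\delta}\sim c_g\,\mu(\delta), \]
and the proportion of isolated curves with moduli outside $M'$ tends to $0$.
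Proposition~\ref{mass} and Lemma~\ref{estimates}(b) complete the proof. \qed

\end{document}
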